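\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Loc}{\operatorname{Loc}}
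\newcommand{\Rem}{\operatorname{Rem}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dd}{\,\mathrm d}

\title[Critical stochastic PDEs at weak coupling]{Critical Stochastic PDEs at Weak Coupling\\ without Regularity Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a convergence theorem for a general class of nonlinear stochastic PDEs in their critical dimension, where regularity structures do not apply. The equations are semilinear systems with polynomial nonlinearity and additive noise. The noise is smoothed at scale $\eps$ and has variance $\theta/\log(1/\eps)$, with $\theta$ small and fixed. The solution converges to that of a nonlinear PDE, with Gaussian fluctuations, and the coefficients of the limit are obtained by running the one-loop renormalisation group flow for time $\theta$. The theorem covers the two-dimensional KPZ equation with an arbitrary quadratic form, and the $\Phi^4$ and Yang--Mills Langevin equations in four dimensions. The proof uses germs which depend nonlinearly on a background field. It needs no exact transform and no invariant measure, and the noise need not be Gaussian.
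\end{abstract}

\maketitle

\section{Introduction}

Take a semilinear stochastic PDE whose linear part, nonlinearity and noise all scale in the same way, and smooth the noise at a small length $\eps$. Does the solution have a limit as $\eps\downarrow0$, and which equation does the limit solve?

Two standard examples are
\begin{align}
\partial_t\fh&=\Delta\fh+\langle\nabla\fh,\Lambda\nabla\fh\rangle+g\,\xi_\eps&&\text{in dimension }2,\label{eq:kpz}\\
\partial_tu&=\Delta u+\lambda u^3+M_\eps u+g\,\xi_\eps&&\text{in dimension }4,\label{eq:phi}
\end{align}
where $\Lambda$ is a symmetric matrix and $M_\eps$ is a counterterm. Such equations are called \emph{critical}. They lie just outside the theory of regularity structures \cite{Hai14}, and the reason can be read from the Reconstruction Theorem in the form given by Caravenna and Zambotti \cite{CZ20}. A $\gamma$-coherent germ determines a unique distribution when $\gamma>0$. At $\gamma=0$ the error bound contains a logarithm, which they show to be unavoidable. For a subcritical equation each Picard iteration raises $\gamma$, so a finite expansion is enough. For a critical equation the iterations gain nothing, infinitely many terms matter, and every dyadic scale contributes the same amount.

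The logarithm can be balanced by the \emph{weak coupling} $g^2=\theta/\log(1/\eps)$. Physics then predicts that the coefficients of the equation change by a finite amount between the scales $\eps$ and $1$, following an explicit ODE, the \emph{one-loop flow}. We prove this prediction for small $\theta$, see Theorem~\ref{th:main}. The result applies to every critical polynomial system with additive noise whose unknown has positive scaling dimension and which has a reflection symmetry. Equation \eqref{eq:kpz} is included through $u=\nabla\fh$.

In place of a finite expansion we attach to each scale a local description of the right-hand side, which is a holomorphic function of the coarser part of the solution. These \emph{nonlinear germs} are never expanded beyond third order in the noise. All higher terms are controlled together by Cauchy estimates.

\subsection*{A look at the literature}

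The subcritical theory is due to Hairer \cite{Hai14}, and was completed in \cite{BHZ19,CH16,BCCH21}. Results at criticality have relied on special features of the equation. For \eqref{eq:kpz} with $\Lambda$ a multiple of the identity, the Cole--Hopf transform gives Gaussian fluctuations at weak coupling \cite{CD20,Gu20,CSZ20}, and leads to the Stochastic Heat Flow at the critical value of $\theta$ \cite{CSZ23}. When $\Lambda$ has trace zero, and for the Burgers equation, the invariant measure is Gaussian and the generator can be analysed \cite{CET23,CGT24}. Martingale methods apply to heat equations with multiplicative noise \cite{DG22}. Most recently Gabriel--Rosati \cite{GR26} and Deng--Shen \cite{DS26} studied the linear Anderson model in dimension four through its perturbation series, the latter proving convergence at small coupling as a case study for critical equations. We know of no earlier theorem for a general class of nonlinear critical equations. The conclusions for \eqref{eq:kpz} with general $\Lambda$, for \eqref{eq:phi} and for the Yang--Mills equation appear to be new.

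Several ingredients have a long history. The one-loop flow comes from physics \cite{FNS77}, and for \eqref{eq:kpz} it was computed by Wolf \cite{Wol91}. Effective forces were introduced in subcritical stochastic PDEs by Kupiainen \cite{Kup16} and developed by Duch \cite{Duc21}. The extraction of local terms is standard in constructive field theory \cite{GK85,BBS19}, and the separation of typical and exceptional regions goes back at least to \cite{BK91}. The gain from independence in reconstruction bounds is the subject of \cite{Ker21}. Kernels with vanishing moments are used as in \cite{Hai14}, and we build them by the tweaking device of \cite{CZ20}. Our contribution is a way to control the nonlinear iteration through an unbounded number of equally important scales, including the noise that it creates.

\subsection*{Outline of the paper}

Section~\ref{sec:not} fixes the notation. Section~\ref{sec:eq} describes the equations and their flow, and Section~\ref{sec:main} states the theorem. Sections~\ref{sec:germs}--\ref{sec:avg} develop the tools, and Sections~\ref{sec:flow}--\ref{sec:conv} contain the proof. Section~\ref{sec:app} gives applications.

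\section{Notation}\label{sec:not}

We write $z=(t,x)\in\R^{1+d}$ and fix an integer $\fs\ge1$, equal to $2$ for the heat operator. We set
\[
\fd=\fs+d,\qquad \lambda z=(\lambda^{\fs}t,\lambda x),\qquad |z|=\max\{|t|^{1/\fs},|x_1|,\dots,|x_d|\},
\]
and $|\alpha|=\fs\alpha_0+\alpha_1+\dots+\alpha_d$ for a multi-index. Balls $B(z,\rho)$, degrees of polynomials in $z$ and homogeneity refer to this scaling. Functions on $\R\times\T^d$ are viewed as periodic functions on $\R^{1+d}$. The indicator of $\{t>0\}$ is $\one_+$.

Fix $r=2\fd+4$. Let $\cB$ be the set of test functions supported in $B(0,1)$ with $\|\psi\|_{C^r}\le1$, and put $\psi^\lambda_z=\lambda^{-\fd}\psi(\lambda^{-1}(\cdot-z))$. We fix an even test function $\vartheta\ge0$ supported in $B(0,1)$ with $\int\vartheta=1$. When working at scale $2^{-n}$ we write $\vartheta_y$ for $\vartheta^{2^{-n}}_y$.

The norm of $L^q(\mathbb P)$ is $\|\cdot\|_q$. The constants $c,C>0$, and those hidden in $\lesssim$, may change from line to line. They never depend on $\eps$ or on the scale.

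\section{Critical equations and the one-loop flow}\label{sec:eq}

The unknown $u$ takes values in a Euclidean space $E$, and the noise in a Euclidean space $E'$.

\begin{assumption}[Kernel]\label{as:K}
The kernel $K:\R^{1+d}\setminus\{0\}\to L(E',E)$ is smooth, vanishes for $t<0$, and is homogeneous of degree $\kappa-\fd$, with $0<\kappa<\fd/2$.
\end{assumption}

It follows that $K$ decays rapidly in $x$ on bounded time intervals. White noise has scaling dimension $\fd/2$, so $u$ has dimension
\[
\delta=\fd/2-\kappa>0.
\]
A monomial $\partial^{\alpha_1}u_{i_1}\cdots\partial^{\alpha_k}u_{i_k}$, $k\ge1$, has dimension $k\delta+\sum|\alpha_j|$. It is \emph{critical} if this equals $\fd/2$ and \emph{relevant} if it is smaller. Let $\cV$ and $\cR$ be the finite-dimensional spaces of $E'$-valued combinations of critical and of relevant monomials. We fix $P\in\cV$ without linear part.

\begin{assumption}[Noise]\label{as:xi}
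The field $\xi_\eps:\R\times\T^d\to E'$ is centred and stationary, and its restrictions to sets at distance more than $\eps$ are independent. The matrix $\Sigma^0=\int\Cov(\xi_\eps(0),\xi_\eps(z))\dd z$ does not depend on $\eps$, and $\|\sup_{B(0,\eps)}|\xi_\eps|\,\|_q\lesssim\eps^{-\fd/2}\sqrt q$ for $q\ge2$.
\end{assumption}

Mollified white noise is the basic example.

\begin{assumption}[Symmetry]\label{as:S}
There is a sign $\iota$ with the following property. Put $Su(t,x)=-u(t,-x)$ for $E$-valued and $Sf(t,x)=\iota f(t,-x)$ for $E'$-valued functions. Then $S$ commutes with $K*$ and with $P$, and preserves the law of $\xi_\eps$.
\end{assumption}

Given $M_\eps\in\cR$ and a smooth force $h$ vanishing for $t\le0$, we study
\begin{equation}\label{eq:spde}
u_\eps=K*\one_+\big(P(u_\eps)+M_\eps(u_\eps)+h+g\,\xi_\eps\big),\qquad g^2=\frac{\theta}{\log(1/\eps)}.
\end{equation}
This is a Cauchy problem with zero initial condition. Only derivatives of order $|\alpha|<\kappa$ occur in $P$ and $M_\eps$, and for these $\partial^\alpha K$ is integrable on bounded time intervals. Picard iteration therefore gives a unique maximal solution.

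\begin{example}\label{ex:list}
Let $G$ be the heat kernel.
\begin{itemize}
\item For $d=2$, $K=\nabla G$ and $P$ quadratic, we have $\kappa=\delta=\iota=1$. This gives all systems of KPZ or Burgers type. Here $S$ commutes with no nonzero element of $\cR$.
\item For $d=4$ and $K=G$, we have $\kappa=2$, $\delta=1$, $\iota=-1$. Then $P$ is any combination of terms $u^3$ and $u\,\partial_xu$. The elements of $\cR$ which commute with $S$ are linear maps without derivatives.
\end{itemize}
\end{example}

\subsection*{The flow}

Let $V\in\cV$ have a small linear part $W$ and quadratic part $V_2$. Let $\xi_\Sigma$ be white noise with covariance matrix $\Sigma$. Denote by $\tilde K$ the Fourier multiplier $\hat K(1-\hat W\hat K)^{-1}$. The equation linearised at a background field $\varphi$ is formally solved by
\[
w=\sum_{j\ge0}\big(\tilde K\,D(V-W)(\varphi)\big)^j\tilde K\xi_\Sigma .
\]
Consider the two formal expressions
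\begin{equation}\label{eq:loop}
\tfrac12\,\E\big[D^2V(\varphi)(w,w)\big],\qquad
\int\Cov\big(V_2(\tilde K\xi_\Sigma)(0),V_2(\tilde K\xi_\Sigma)(z)\big)\dd z .
\end{equation}
Each is a divergent integral over one frequency $\omega\in\R^{1+d}$. In the first, evaluate the $k$-linear term in $\varphi$ on plane waves, Taylor expand the integrand in their frequencies, and keep the terms of degree $\fd/2-k\delta$. These are the symbols of critical monomials, and their coefficients are homogeneous in $\omega$ of degree $-\fd$. The integrand of the second expression is already homogeneous of degree $-\fd$.

\begin{definition}[One-loop flow]
Restricting these integrals to $1\le|\omega|\le e$ defines an element $B_1(V,\Sigma)\in\cV$ and a matrix $B_2(V,\Sigma)$.The \emph{one-loop flow} is the solution of
\begin{equation}\label{eq:ode}
\tfrac{\mathrm d}{\mathrm ds}(V,\Sigma)=(B_1,B_2)(V,\Sigma),\qquad (V,\Sigma)(0)=(P,\Sigma^0).
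\end{equation}
\end{definition}

The vector field is smooth for small $W$. By homogeneity, the shell $1\le|\omega|\le e$ may be replaced by any fundamental domain of the dilation by $e$.

\section{The main theorem}\label{sec:main}

\begin{theorem}[Weak coupling limit]\label{th:main}
Under Assumptions~\ref{as:K}--\ref{as:S} there are $\theta_0,h_0>0$ with the following property. For $0<\theta\le\theta_0$ the flow \eqref{eq:ode} exists up to time $\theta$; call $(V_\theta,\Sigma_\theta)$ its final value. There are deterministic $M_\eps\in\cR$, commuting with $S$, such that for every $h$ with $\|h\|_{C^r}\le h_0$ the following hold as $\eps\downarrow0$.
\begin{enumerate}
\item With probability tending to one, the solution $u_\eps$ of \eqref{eq:spde} exists on $[0,1)$.
\item $u_\eps$ converges in probability to the small solution $\bar u$ of
\[
\bar u=K*\big(V_\theta(\bar u)+h\big).
\]
\item There are deterministic $\bar u_\eps\to\bar u$, equal to zero if $h=0$, such that $g^{-1}(u_\eps-\bar u_\eps)$ converges in law to the Gaussian field $w$ which solves
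\[
w=K*\big(DV_\theta(\bar u)\,w+\one_+\xi_{\Sigma_\theta}\big).
\]
\end{enumerate}
The limits are taken in the sense of distributions on $(-\infty,1)\times\T^d$.
\end{theorem}

The two limiting equations are well posed, as we check in Section~\ref{sec:conv}.

\begin{remark}[Universality]
The limit depends on the noise only through $\Sigma^0$. The linear part of $V_\theta$ modifies the linear operator, and $\Sigma_\theta-\Sigma^0$ is noise created by the nonlinearity. Neither effect vanishes as $\eps\downarrow0$.
\end{remark}

\begin{remark}[Scope]
We need $\theta$ small. For the two solvable cases of \eqref{eq:kpz}, the results of \cite{CSZ20,CET23} reach larger $\theta$. Equations with $\delta=0$, such as the Anderson model, are not covered.
\end{remark}

\subsection{Guide to the proof}

Throughout, $N$ is the integer with $2^{-N-1}<\eps\le2^{-N}$, and
\begin{equation}\label{eq:par}
p=2\fd N,\qquad L=\lceil\log N\rceil^2,\qquad J=L^7 .
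\end{equation}
Thus $g^2N\log2\to\theta$ and $g^2p\lesssim\theta$. Moreover $gJ^C\to0$, and $2^{-cL}$ is smaller than every power of $g$; we call such quantities \emph{negligible}.

We split $K$ into dyadic pieces and remove them one at a time, starting from the finest. At scale $2^{-n}$ this leaves a germ $H_n$. Under a change of scale, everything in $H_n$ contracts except a local polynomial in its mean and the variance of its noise term at frequency zero (Section~\ref{sec:avg}). The critical part of the polynomial and the variance follow the one-loop flow, and the relevant part is cancelled by $M_\eps$ (Section~\ref{sec:flow}). To keep the iteration well defined we truncate $H_n$ where it is large. Moment bounds of order $p$ show that, with high probability, the truncation is never used (Section~\ref{sec:conv}).

\section{Nonlinear germs}\label{sec:germs}

A \emph{field} is a $C^r$ function $\varphi:\R^{1+d}\to E\otimes\mathbb C$. We set
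\[
\|\varphi\|_n=\max_{\alpha_0+\dots+\alpha_d\le r}2^{-n(\delta+|\alpha|)}\|\partial^\alpha\varphi\|_\infty,
\qquad\text{so that}\qquad\|\varphi\|_{n+1}\le2^{-\delta}\|\varphi\|_n .
\]

\begin{definition}[Germs]
A \emph{germ of range $R$ at scale $n$} is a random holomorphic map $H$ from a ball of fields to $E'\otimes\mathbb C$-valued distributions, with the following property. For every open set $O$, the restriction of $H(\varphi)$ to $O$ is a measurable function of the restrictions of $\varphi$ and $\xi_\eps$ to $O+B(0,R2^{-n})$. Its \emph{size} at $z$ is
\[
|H|_n(z)=2^{-n\fd/2}\sup_{\varphi}\ \sup_{\psi\in\cB}\big|H(\varphi)(\psi_z^{2^{-n}})\big| .
\]
A \emph{graded germ} is a sequence $H=(H_R)_{R\ge1}$, where $H_R$ has range $R$. We also write $H$ for $\sum_RH_R$.
\end{definition}

We use two norms on graded germs:
\begin{align*}
\|H\|_{n,q}&=\sup_{R,z}16^R\,\big\||H_R|_n(z)\big\|_q&&\text{with sizes taken on }\|\varphi\|_n<2^\delta,\\
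[H]_{n,q}&=\sup_{R,z}6^R\,\big\||H_R|_n(z)\big\|_q&&\text{with sizes taken on }\|\varphi\|_n<1 .
\end{align*}
We omit $q$ for deterministic germs, and put
\[
\tn H_n=\sup_{2\le q\le p}q^{-1/2}\|H\|_{n,q}.
\]
A graded germ at scale $m>n$ is regarded as one at scale $n$ by placing $H_R$ in grade $\lceil2^{n-m}R\rceil$. The noise and local polynomials have grade $1$. The norm $\|V\|_n$ of $V\in\cV$ is comparable to a fixed norm $|V|$. For $M\in\cR$ and $m\le n$ we have $\|M\|_n\lesssim2^{-c(n-m)}\|M\|_m$.

At the last scale $n=N$ we modify the definitions. The size is then $2^{-N\fd/2}$ times the supremum of $|H(\varphi)|$ over $B(z,2^{-N})$, and in the norm $\|\cdot\|_{N,q}$ the fields are measured only through their derivatives of order $|\alpha|<\kappa$.

\subsection*{The two versions}

Each germ below comes in two versions. The \emph{stationary} one is built from $\xi_\eps$ and has a translation invariant law. The \emph{causal} one is built from $\one_+\xi_\eps$, acts on fields which vanish for $t\le0$, and has values supported in $\{t\ge0\}$. Their components of grade $R$ agree at points whose distance from $\{t\le0\}$ exceeds $R2^{-n}$. Where this distance exceeds $(R+1)2^{-n}$, we define the size of the causal version to be that of the stationary one. The remaining region is called the \emph{layer}. All norms are maxima over the two versions.

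\subsection*{The local part}

Let $A$ be a deterministic, translation invariant germ of finite range. The $k$-linear term of its Taylor series at $\varphi=0$ can be evaluated on polynomials $\varphi_1,\dots,\varphi_k$. By translation invariance it acts on them as a differential operator with constant coefficients, and it produces a polynomial of degree at most $\sum\deg\varphi_i$.

\begin{definition}[Local part]
$\Loc A$ is the element of $\cV\oplus\cR$ whose $k$-linear term agrees with that of $A$ whenever $k\ge1$ and $k\delta+\sum\deg\varphi_i\le\fd/2$.
\end{definition}

For graded germs $\Loc$ acts on each grade, and it is always computed from the stationary version. Cauchy's estimate gives $\|\Loc A_R\|_n\lesssim R^C\sup_z|A_R|_n(z)$.

\section{Tweaking the kernel}\label{sec:kernel}

Let $\chi_0$ be smooth, even in $x$, supported in $B(0,1)$ and equal to $1$ near $0$. Put $\chi=\sum_{i=0}^{\fd+1}c_i\chi_0(2^i\cdot)$, where the $c_i$ solve the Vandermonde system
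\[
\sum_ic_i=1,\qquad\sum_ic_i2^{-i(\kappa+l)}=0\quad(l=0,\dots,\fd).
\]
Then $\chi=1$ near $0$, and by homogeneity $\int K\chi\,z^\alpha\dd z=0$ for $|\alpha|\le\fd$. We write $K=G_{-1}+G_0+\dots+G_N$, where
\[
G_{-1}=K(1-\chi),\qquad G_n=K\big(\chi(2^n\cdot)-\chi(2^{n+1}\cdot)\big)\ \ (0\le n<N),\qquad G_N=K\chi(2^N\cdot).
\]
All pieces except $G_N$ are smooth. For $n\ge0$ the kernel $G_n$ is supported in $B(0,2^{-n})$ and annihilates polynomials of degree at most $\fd$. We also note that
\begin{equation}\label{eq:kill}
G_n*e=0\quad(-1\le n\le N)\qquad\text{if $e$ depends only on $t$ and $Se=e$}.
\end{equation}
Indeed, $G_n*e$ is then constant in $x$ and invariant under $u\mapsto-u(t,-x)$.

\begin{lemma}[The logarithm]\label{le:log}
Let $\Gamma=G_{n+1}+\dots+G_{n+J}$ with $n+J<N$. Let $f=f^0+sf^1+s^2f^2+\cdots$ be the formal solution on $\R^{1+d}$ of
\[
f=s\,\xi_\Sigma+V(\varphi+\Gamma*f).
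\]
Uniformly for small $V\in\cV$ and bounded $\Sigma$, the critical part of $\Loc\E f^2$ is $J\log2\cdot B_1(V,\Sigma)+O(1)$. At $\varphi=0$, the covariance of $f^2$ has integral $J\log2\cdot B_2(V,\Sigma)+O(1)$.
\end{lemma}

\begin{proof}
By scaling take $n=-1$. The function $\hat G_0$ is of Schwartz class and vanishes to order greater than $\fd$ at the origin. Summing over the scales, for $|\alpha|\le\fd/2$ we get
\begin{align*}
|\partial^\alpha(\hat\Gamma-\hat K)(\omega)|&\lesssim|\omega|^{-\kappa-|\alpha|}\big(|\omega|^{-1}+2^{-J}|\omega|\big)&&\text{if }1\le|\omega|\le2^J,\\
|\partial^\alpha\hat\Gamma(\omega)|&\lesssim|\omega|^{-\kappa-|\alpha|}\,2^J|\omega|^{-1}&&\text{if }|\omega|\ge2^J,
\end{align*}
and $|\partial^\alpha\hat\Gamma|\lesssim1$ if $|\omega|\le1$. In particular $|\hat W\hat\Gamma|\lesssim|W|$, so $1-\hat W\hat\Gamma$ is invertible and the formal solution is unique.

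With $u^0=\varphi+\Gamma*f^0$ and $u^1=\Gamma*f^1$, we have
\[
f^2=\big(1-DV(u^0)\Gamma\big)^{-1}\tfrac12D^2V(u^0)(u^1,u^1).
\]
Since $\Gamma$ annihilates polynomials, in $\Loc\E f^2$ we may replace $u^0$ by $\varphi$ and drop the inverse. At $\varphi=0$ the inverse is a multiplier equal to $1$ at frequency zero. The two quantities are therefore given by \eqref{eq:loop} with $\Gamma$ in place of $K$. By the bounds above they differ by $O(1)$ from the homogeneous integrals over $1\le|\omega|\le2^J$.
\end{proof}

\section{Integrating out one scale}\label{sec:step}

Fix a scale $n$. For a graded germ $H$ put $\|H\|_*=\sup_{R,z}8^R|H_R|_n(z)$, with sizes taken on $\|\varphi\|_n<2^\delta$. For $|\zeta|\le7$ put $H^\zeta=\sum_R\zeta^{R+3}H_R$.

Convolution with $G_n$ maps distributions of size at most $1$ to fields with $\|\cdot\|_n\lesssim1$. Hence there is $\eta_0>0$ such that, if $\|H\|_*<\eta_0$ and $\|\varphi\|_n<1$, the equation
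\begin{equation}\label{eq:step}
f=H^\zeta(\varphi+G_n*f)
\end{equation}
has a unique small solution by contraction. It is holomorphic in $(\zeta,\varphi,H)$.

\begin{definition}
$\cQ_n(H)_R$ is the coefficient of $\zeta^R$ in $f-H^\zeta(\varphi)$.
\end{definition}

Thus $H+\cQ_n(H)$ solves $f=H(\varphi+G_n*f)$. The map $\cQ_n$ is holomorphic, and Cauchy's estimate gives
\begin{equation}\label{eq:quad}
\sup_{R,z}7^R|\cQ_n(H)_R|_n(z)\lesssim\|H\|_*^2 .
\end{equation}
Iterating \eqref{eq:step} shows that $\cQ_n(H)_R$ is a finite sum of terms, each made of derivatives of $H_{R_1},\dots,H_{R_k}$ joined by $k-1\ge1$ kernels $G_n$, with $\sum(R_i+3)=R$. We draw four consequences.
\begin{itemize}
\item[(Q1)] $\cQ_n(H)_R$ has range $R$, even if each $H_{R'}$ has range $R'+2$.
\item[(Q2)] A summand of $H$ which does not depend on $\varphi$ enters $\cQ_n(H)$ only through its convolution with $G_n$.
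\item[(Q3)] If $T$ is deterministic and translation invariant, then $\cQ_n(T)(0)=0$ and $\Loc\cQ_n(T)=0$. Indeed, the innermost kernel acts on a polynomial. The same then holds for $D\cQ_n(T)T'$, if $T'$ is another such germ.
\item[(Q4)] For such $T$, the distribution $(D\cQ_n(T)Y)(0)$ is obtained from $G_n*Y(0)$ by a deterministic convolution operator.
\end{itemize}

\subsection*{Truncation}

Fix a small $\eta\ll\eta_0$ and a Lipschitz function $\chi_1:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a graded germ $H$ of arbitrary size define
\[
\tilde H_R=\int\chi_1\big(8^R|H_R|_n(y)/\eta\big)\,\vartheta_y\,H_R\dd y .
\]
Then $\tilde H_R$ has range $R+2$, and $\|\tilde H\|_*\lesssim\eta$ surely. So $\cQ_n(\tilde H)$ is always a well-defined graded germ, and $[\cQ_n(\tilde H)]_{n,\infty}\lesssim\eta^2$. Its causal and stationary versions agree where they should, by (Q1) and our convention on sizes.

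\begin{lemma}[Expansion]\label{le:exp}
Let $H=T+X$, with $T$ deterministic and $\|T\|_n\le\eta/2$. For $k\ge2$ and $q\ge1$,
\begin{gather*}
[D\cQ_n(T)Y]_{n,q}\lesssim\eta\|Y\|_{n,q},\qquad
[D^k\cQ_n(T)(Y_1,\dots,Y_k)]_{n,q}\lesssim_k\prod_i\|Y_i\|_{n,kq},\\
\Big[\cQ_n(\tilde H)-\sum_{i<k}\tfrac1{i!}D^i\cQ_n(T)(X,\dots,X)\Big]_{n,q}\lesssim_{k,\eta}\|X\|_{n,kq}^k .
\end{gather*}
Let $\Rem$ be the last germ for $k=2$. With constants independent of $\eta$ and $q$, we have $[\Rem]_{n,q}\lesssim\|X\|_{n,2q}^2$ and
\begin{equation}\label{eq:rem}
[\Rem]_{n,q}\lesssim q\,\tn X_n\big(\tn X_n+\eta/\sqrt p\big)\qquad(2\le q\le p).
\end{equation}
\end{lemma}

\begin{proof}
Fix $R$ and $z$, and let $\mathsf x$ be the supremum of $8^{R'}|X_{R'}|_n(y)$ over $R'\le R$ and $y\in B(z,(R+5)2^{-n})$. A partition of unity gives $\|\mathsf x\|_q\lesssim R^C\|X\|_{n,q}$. By (Q1), to compute the grade $R$ near $z$ we may discard the higher grades of $X$ and multiply the others by a smooth cutoff. After this $\|X\|_*\lesssim\mathsf x$. The same applies to the $Y_i$, so the first two bounds follow from \eqref{eq:quad} and Cauchy's estimates. The factors $R^C$ are absorbed in passing from $7^{-R}$ to $6^{-R}$.

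If $\mathsf x\le\eta/2$, the truncation is inactive in the relevant ball, and Taylor's formula bounds the remainder by $C7^{-R}\mathsf x^k$. If $\mathsf x>\eta/2$, we bound each term separately. This gives the third bound, and for $k=2$ it gives $|\Rem_R|_n(z)\lesssim7^{-R}\mathsf x\min(\mathsf x,\eta)$. For $q\le p/2$ we bound the minimum by $\mathsf x$. For $p/2<q\le p$ we bound it by $\eta$ and use $\sqrt q\lesssim q/\sqrt p$. This proves \eqref{eq:rem}.
\end{proof}

\section{Basic estimates on averages}\label{sec:avg}

Let $X_1,\dots,X_I$ be independent centred real random variables. We use Rosenthal's inequality in the form \cite{Pin94}
\begin{equation}\label{eq:ros}
\Big\|\sum X_i\Big\|_q\lesssim\sqrt q\,\Big(\sum\|X_i\|_2^2\Big)^{1/2}+q\,\big\|\max_i|X_i|\big\|_q\qquad(q\ge2).
\end{equation}
If $\|X_i\|_q\le a\sqrt q+bq$ for $2\le q\le p$, then in the same range
\begin{equation}\label{eq:bern}
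\Big\|\sum X_i\Big\|_q\lesssim(a+b)\sqrt{qI}+bq .
\end{equation}
To see this, symmetrise and expand an even power. Then compare term by term with the case where $X_i$ is $Ca$ times a Gaussian plus $Cb$ times a symmetric exponential variable.

A \emph{random distribution} will be a graded germ which does not depend on $\varphi$. For two jointly stationary ones, define the matrix
\[
\langle Y,Y'\rangle=\int_{\R\times\T^d}\Cov\big(Y(\vartheta_0),Y'(\vartheta_z)\big)\dd z,\qquad\sigma(Y)^2=\tr\langle Y,Y\rangle .
\]
This is the spectral density at frequency zero. It does not depend on $\vartheta$ or on the scale, $\sigma$ is a seminorm, and $\sigma(Y)\lesssim[Y]_{m,2}$ at any scale $m$. We call $Y$ \emph{null} if $\sigma(Y)=0$. By (Q4), $(D\cQ_n(T)Y)(0)$ is always null.

The next lemma plays the role of the reconstruction bound.

\begin{lemma}[Change of scale]\label{le:scale}
Let $n<m$ and $j=m-n$. Let $Y$ be a centred graded germ at scale $m$, and fix $q\ge2$.
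\begin{enumerate}
\item[(a)] If $A$ is deterministic, then $\|A-A(0)-\Loc A\|_n\lesssim2^{-cj}[A]_m$.
\item[(b)] We have $\|Y-Y(0)\|_{n,q}\lesssim_q2^{-cj}[Y]_{m,q}$ and $\|Y(0)\|_{n,q}\lesssim_q[Y]_{m,q}$. If $[Y]_{m,q'}\le a\sqrt{q'}+bq'$ for all $2\le q'\le p$, then
\[
\tn{Y-Y(0)}_n\lesssim2^{-cj}(a+b\sqrt p),\qquad\tn{Y(0)}_n\lesssim a+b+2^{-cj}b\sqrt p .
\]
\item[(c)] Let $m<N$, and let $T$ be deterministic with $T(0)=0$ and $\|T\|_m\le\eta/2$. Then $\|D\cQ_m(T)Y\|_{n,q}\lesssim_q\eta\,2^{-cj}\|Y\|_{m,q}$, and the same holds for $\tn\cdot$. For $D\cQ_m(T)-D\cQ_m(T')$ the factor $\eta$ can be replaced by $\|T-T'\|_m$.
\item[(d)] If $Y$ is a random distribution and $j=L$, then $\tn Y_n\lesssim\sigma(Y)+o(1)\tn Y_m$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $2^{-m}=1$, and fix a grade $R$. Factors $R^C$ are harmless, because the new grade $R'$ satisfies $R\ge2R'-1$ and $6^2>16$. We have to bound $2^{j\fd/2}Y_R(\varphi)(\psi)$, where
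\[
|\partial^\alpha\varphi|\lesssim2^{-j(\delta+|\alpha|)},\qquad|\partial^\alpha\psi|\lesssim2^{-j(\fd+|\alpha|)},
\]
and $\psi$ is supported in a ball $O$ of volume of order $2^{j\fd}$. If $O$ wraps around the torus, we split it into boundedly many pieces.

\emph{Taylor expansion.} Write $Y_R(\varphi)(\psi)=\int Y_R(\varphi)(\vartheta_y\psi)\dd y$. The integrand depends on $\varphi$ only in $B(y,R+1)$. Expand $\varphi$ and $\psi$ around $y$, and $Y_R$ around $\varphi=0$. Cauchy's estimates give
\begin{equation}\label{eq:taylor}
2^{j\fd/2}Y_R(\varphi)(\psi)=\sum_\tau2^{-j(\fd/2+\dim\tau)}\int a_\tau(y)\,\tau(y)\dd y
+O\Big(R^C2^{-cj}\,2^{-j\fd}\!\int_{2O}|Y_R|_m(y)\dd y\Big).
\end{equation}
Here $\tau$ runs over the products $\partial^{\alpha_1}\varphi\cdots\partial^{\alpha_k}\varphi\,\partial^\beta\psi$, $k\ge0$, normalised to be of order one, for which
\[
\dim\tau:=k\delta+\textstyle\sum|\alpha_i|+|\beta|\le\fd/2 .
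\]
The coefficient $a_\tau(y)$ is the $k$-linear term of $Y_R$, evaluated on monomials centred at $y$ and tested against $\vartheta_y$ times a monomial. It depends on the noise only in $B(y,R+1)$, and $|a_\tau(y)|\lesssim R^C|Y_R|_m(y)$. The constant $c$ is the gap between $\fd/2$ and the next possible dimension. If the Taylor polynomials do not fit in the unit ball of fields, then $2^j\lesssim R^C$ and \eqref{eq:taylor} is trivial.

In the layer we apply \eqref{eq:taylor} only to $Y_R(0)$. A causal field vanishes to order $r$ at $t=0$, so its local norm there is $O(R^C2^{-jr})$. Since $r>\fd/2$, Schwarz's lemma shows that $Y_R-Y_R(0)$ is absorbed in the error term.

\emph{Proof of (a).} For $A-A(0)-\Loc A$ all the $a_\tau$ vanish.

\emph{Proof of (b).} Expand $\tau$ in a Fourier series on a box containing $O$. By our choice of $r$ the coefficients are $O((1+|l|)^{-d-3})$, $l\in\mathbb Z^{1+d}$, uniformly in $\varphi$ and $\psi$. So it suffices to estimate $\int a_\tau\mathsf e_l$ for a fixed Fourier mode $\mathsf e_l$. This is a sum over $I\asymp2^{j\fd}$ unit boxes, which split into $O(R^\fd)$ families of independent centred variables. By \eqref{eq:ros} the term $\tau$ in \eqref{eq:taylor} is bounded in $L^q$ by $R^C6^{-R}2^{-j\dim\tau}[Y]_{m,q}$. By \eqref{eq:bern} it is bounded in $L^{q'}$ by
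\[
R^C6^{-R}2^{-j\dim\tau}\big((a+b)\sqrt{q'}+2^{-j\fd/2}bq'\big).
\]
The only term with $\dim\tau=0$ is $\tau=\psi$. It belongs to $Y(0)$, and we call its coefficient $a_0$. This proves (b).

\emph{Proof of (c).} By (b) and Lemma~\ref{le:exp}, only the coefficient $a_0$ of $D\cQ_m(T)Y$ remains. Since $\int G_m=0$, we can write $G_m=\sum_i\partial_iG^{(i)}$, with $G^{(i)}$ smooth and supported in $B(0,1)$. By (Q4), $a_0=\sum_i\partial_ia^{(i)}+a'$. Here $a^{(i)}$ and $a'$ are centred and obey the same bounds as $a_0$, and $a'$ lives in a strip $|t|\lesssim R^\fs$ (it is absent in the stationary version). Integrating by parts gains $2^{-j}$ for $a^{(i)}$. The strip contains only $O(R^C2^{j(\fd-\fs)})$ boxes, which gains $2^{-j\fs/2}$ for $a'$. The last claim follows by Cauchy's estimate in $T$.

\emph{Proof of (d).} Again only $2^{-j\fd/2}\int a_0\mathsf e_l$ remains, where now we sum $a_0$ over the grades. Put $\rho=2^{j/2}$. The grades $R>\rho/4$ contribute $O(2^{Cj}6^{-\rho/4})\tn Y_m$, with the required decay in the new grade, and can be dropped. Cut the domain into $O(\rho^\fd)$ boxes of radius $\rho$. They form boundedly many independent families.

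By \eqref{eq:bern}, the integral over one box has $L^q$ norm $O(\sqrt q\,\rho^{\fd/2}\tn Y_m)$. On a box $\mathsf e_l$ varies by $O(|l|/\rho)$, and the covariance of $a_0$ decays exponentially. So the $L^2$ norm of the integral is at most
\[
C\rho^{\fd/2}\big(\sigma(Y)+(1+|l|)\rho^{-1/2}\tn Y_m\big),
\]
except for a fraction $O(1/\rho)$ of boxes near $t=0$. For $4\le q\le p$, inequality \eqref{eq:ros} now gives
\[
\Big\|2^{-j\fd/2}\int a_0\mathsf e_l\Big\|_q\lesssim\sqrt q\,\big(\sigma(Y)+(1+|l|)\,p\,2^{-cj}\tn Y_m\big).
\]
We sum over $l$ and note that $p2^{-cL}\to0$.
\end{proof}

\begin{lemma}[Wick's rule]\label{le:wick}
Let $n<m'$. Let $Y_1,\dots,Y_k$ be centred, jointly stationary random distributions with $\|Y_i\|_{m',k}\lesssim g$. Let $\psi_1,\dots,\psi_k$ be elements of $\cB$ rescaled to scale $2^{-n}$, with arbitrary centres. Up to $O(g^k2^{-c(m'-n)})$, the joint cumulant of the variables $2^{-n\fd/2}Y_i(\psi_i)$ is the same as for white noises with covariances $\langle Y_i,Y_{i'}\rangle$.

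The same holds if $\psi_k$ is replaced by the constant $2^{n\fd}$ on $\R\times\T^d$. It also holds for the causal versions, with the white noises multiplied by $\one_+$.
\end{lemma}

\begin{proof}
Put $j=m'-n$ and decompose each $\psi_i$ with a partition of unity at scale $2^{-m'}$. Each piece of grade $R$ is $O(g16^{-R}2^{-j\fd/2})$ in $L^k$. A joint cumulant of pieces vanishes unless their ranges form a connected set. There are $O(R^C2^{j\fd})$ such configurations, where $R$ is the largest grade. The total is $O(g^k2^{j\fd(1-k/2)})$, which settles the case $k\ge3$. For $k=2$ we may replace the test functions by their values at one point of the configuration, and ignore the layer. The error is $O(g^22^{-j})$.
\end{proof}

We apply this to expressions of the following kind. Start from a random distribution $Y$, and compose derivatives of $\cQ_n,\dots,\cQ_m$ at deterministic translation invariant germs, with $m<N$, so as to get a $k$-linear function of $Y$. Evaluate the result at $\varphi=0$, or take a Taylor coefficient on polynomials, and test it at scale $n$. We call this a \emph{filtered polynomial of depth $m$}. By (Q2) it is a continuous $k$-linear function of the smooth fields $G_i*Y$. So it equals
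\begin{equation}\label{eq:filter}
\int b(y_1,\dots,y_k)\,Y(y_1)\cdots Y(y_k)\dd y_1\cdots\mathrm dy_k ,
\end{equation}
where $b$ is found by inserting the fields $G_i(\cdot-y_1),\dots,G_{i'}(\cdot-y_k)$.

The kernel $b$ is smooth, decays exponentially at scale $2^{-n}$, and \emph{has zero integral in each variable}. Each of the $m-n$ changes of scale costs at most a constant factor in its derivatives. By a partition of unity and Fourier series, $b$ is therefore a sum of tensor products of test functions at scale $n$, normalised as in Lemma~\ref{le:wick}, with total weight at most $2^{C(m-n)}$. Hence \emph{moments of filtered polynomials of depth $m$, in distributions of size $O(g)$ at scale $m'$, obey Wick's rule for white noise up to $O(2^{C(m-n)-c(m'-n)})$.}

\section{Proof of the main theorem: the flow}\label{sec:flow}

\subsubsection*{Step 0. Setup}

Replacing $u$ by a large multiple of itself makes $P$ as small as we like. It multiplies $\theta$ and $h$ by constants and leaves the statement unchanged. We choose $\eta$ small and assume $|P|\le\eta^2$. We then choose a constant $A$, then $\theta_0$ and $h_0$, and finally we take $\eps$ small.

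Fix for the moment arbitrary $M_0,\dots,M_N\in\cR$, commuting with $S$, with $\|M_n\|_n\le g^{3/2}$. Put $V_N=P$, and define for $n=N,N-1,\dots,0$
\begin{equation}\label{eq:H}
\begin{gathered}
H_n=g\,\xi_\eps+V_n+M_n+\sum_{n<m\le N}(Q_m-e_m-\ell_m),\\
Q_n=\cQ_n(\tilde H_n),\qquad e_n=\E Q_n(0),\qquad\ell_n=\Loc\E Q_n,\qquad V_{n-1}=V_n+\ell_n^{\rm crit}.
\end{gathered}
\end{equation}
Here $\ell_n=\ell_n^{\rm crit}+\ell_n^{\rm rel}\in\cV\oplus\cR$. The subtractions are made grade by grade, and in the causal version $\xi_\eps$ is replaced by $\one_+\xi_\eps$. By symmetry $\ell_n$ commutes with $S$, and $e_n$ is a function of $t$ with $Se_n=e_n$. We write
\[
T_n=\E H_n,\qquad X_n=H_n-T_n,\qquad\Xi_n=H_n(0),\qquad\Sigma_n=g^{-2}\langle\Xi_n,\Xi_n\rangle .
\]
Note that $T_n(0)=0$ and $\Sigma_N=\Sigma^0$. We prove by downward induction that
\begin{equation}\label{eq:ind}
\|T_n\|_n\le\eta/2,\qquad\tn{X_n}_n\le Ag,\qquad|\Sigma_n|\le|\Sigma^0|+1 .
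\end{equation}
For $n=N$ this follows from Assumption~\ref{as:xi}.

Suppose that \eqref{eq:ind} holds at scale $m$. Put $\cA_m=D\cQ_m(T_m)$, let $\Rem_m$ be the remainder in Lemma~\ref{le:exp}, and let $Z_m=\Rem_m-\E\Rem_m$. Then
\[
Q_m-\E Q_m=\cA_mX_m+Z_m,\qquad\ell_m=\Loc\E\Rem_m,
\]
the second identity by (Q3). The \emph{new noise} at scale $m$ is
\[
\pi_m:=\Xi_{m-1}-\Xi_m=(\cA_mX_m)(0)+Z_m(0),
\]
and its first term is null. Therefore
\begin{equation}\label{eq:crude}
\|\ell_m\|_m\lesssim A^2g^2,\qquad\sigma(\pi_m)\lesssim A^2g^2 .
\end{equation}

\subsubsection*{Step 1. The first two bounds in \eqref{eq:ind}}

Assume \eqref{eq:ind} at all scales $m>n$. By \eqref{eq:crude}, $|V_n|\lesssim\eta^2+A^2\theta$. Lemma~\ref{le:scale}(a) then gives
\[
\|T_n\|_n\lesssim\eta^2+A^2\theta+g^{3/2},
\]
which implies the first bound.

By \eqref{eq:rem} we have $[Z_m]_{m,q}\le bq$ for $2\le q\le p$, where $b\lesssim Ag(Ag+\eta/\sqrt p)$. Thus
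\[
b\sqrt p\lesssim Ag(A\sqrt\theta+\eta),\qquad Lb=o(g).
\]
Summing Lemma~\ref{le:scale}(b) over $m>n$ gives $\tn{X_n-\Xi_n}_n\lesssim\eta Ag+b\sqrt p$.

If $n+L<N$, write $\Xi_n=\Xi_{n+L}+\sum_{n<m\le n+L}\pi_m$. Apply (d) to the first term, (c) to the terms $(\cA_mX_m)(0)$, and (b) to the terms $Z_m(0)$. This gives
\[
\tn{\Xi_n}_n\lesssim g+o(Ag)+\eta Ag+Lb+b\sqrt p .
\]
If $n+L\ge N$, write $\Xi_n=g\xi_\eps+\sum_{n<m\le N}\pi_m$. We get the same bound, using (b) for $g\xi_\eps$ and for $(\cA_NX_N)(0)$. Altogether
\[
\tn{X_n}_n\le C_0g+CAg(\eta+A\sqrt\theta)+o(g),
\]
where $C_0$ and $C$ do not depend on $\eta,A,\theta$. The second bound follows if $\eta$ is small, $A=2C_0$ and $\theta$ is small.

From now on constants may depend on $A$ and $\eta$, except for those written explicitly as $C\eta$. In Steps 2--5 we assume \eqref{eq:ind} at all scales $k>n$, and we use only those scales.

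\subsubsection*{Step 2. Linearisation}

We will repeatedly use the following form of Gronwall's lemma. For $\eta$ small,
\begin{equation}\label{eq:gron}
x_k\le a_k+C\eta\sum_{k<i\le m}2^{-c(i-k)}x_i\ \ \text{for all $k$}
\quad\Longrightarrow\quad
x_k\lesssim\sum_{k\le i\le m}2^{-c(i-k)/2}a_i .
\end{equation}
We apply it together with Lemma~\ref{le:scale}(c), in $L^q$ with $q\le8$.

Let $k\le m\le m'<N$. Define $s_k=s_k^{m}(\Xi_{m'})$ and $y_k$ by the linear recursions
\[
s_k=\Xi_{m'}+\sum_{k<i\le m}\cA_is_i,\qquad y_k=\sum_{k<i\le m'}Z_i+\sum_{k<i\le m}\cA_iy_i .
\]
We claim that, in the norm $\|\cdot\|_{k,8}$,
\begin{equation}\label{eq:lin}
X_k=s_k+y_k+O\big(g2^{-c(m-k)}\big),\qquad s_k=O(g),\qquad y_k=O\big(g^2(m'-k)\big).
\end{equation}
The last two bounds follow from Lemma~\ref{le:scale}(b) and \eqref{eq:gron}. For the first, note that $X_k=X_{m'}+\sum_{k<i\le m'}(\cA_iX_i+Z_i)$. So $X_k-s_k-y_k$ solves the same linear recursion, with source
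\[
(X_{m'}-\Xi_{m'})+\sum_{m<i\le m'}\cA_iX_i .
\]
This is $O(g2^{-c(m-k)})$ at scale $k$, by Lemma~\ref{le:scale}(b) and (c).

\subsubsection*{Step 3. Freezing the coefficients}

Let $k\le m\le m'<N$ with $m'-k\le2J^2$. Define formal power series $F_k=F_k^0+sF_k^1+s^2F_k^2+\cdots$ by
\[
F_k=s\,\Xi_{m'}+V_m+\sum_{k<i\le m}\cQ_i(F_i).
\]
By \eqref{eq:step} and downward induction, $F_k$ is the formal solution of
\begin{equation}\label{eq:frozen}
f=s\,\Xi_{m'}+V_m\big(\varphi+(G_{k+1}+\dots+G_m)*f\big).
\end{equation}
As in Step 1, $\|F_k^0\|_k\le\eta/2$. Put $\epsilon_k=2^{-c(m-k)}+gJ^2$. We claim that
\begin{equation}\label{eq:freeze}
\|T_k-F_k^0\|_k\lesssim\epsilon_k,\qquad\|X_k-F_k^1\|_{k,8}\lesssim g\,\epsilon_k .
\end{equation}
Indeed,
\begin{align*}
T_k-F_k^0={}&(V_k-V_m)+M_k+\sum_{i>k}(\E\Rem_i-e_i-\ell_i)\\
&+\sum_{i>m}\cQ_i(T_i)+\sum_{k<i\le m}\big(\cQ_i(T_i)-\cQ_i(F_i^0)\big).
\end{align*}
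The first line is $O(g^2J^2+g^{3/2})$, by \eqref{eq:crude} and Lemma~\ref{le:scale}(a). By (Q3), that lemma also applies to every term of the second line. So \eqref{eq:gron} gives the first bound.

Next, $F_k^1$ solves the recursion for $s_k$ with $D\cQ_i(F_i^0)$ in place of $\cA_i$. Lemma~\ref{le:scale}(c) and \eqref{eq:gron} give $s_k-F_k^1=O(g\epsilon_k)$. The second bound then follows from \eqref{eq:lin}. Steps 2 and 3 hold for both versions of the germs.

\subsubsection*{Step 4. The new noise is orthogonal to the finer noise}

We claim that
\begin{equation}\label{eq:orth}
|\langle\pi_k,\Xi_{k'}\rangle|\lesssim g^5L^5\qquad\text{if }k+L^3\le k'<N .
\end{equation}
The Cauchy--Schwarz inequality only gives $g^3$, while the effect that we want to compute is of order $g^4$. We use four auxiliary scales,
\[
m_1=k+L,\qquad m_2=k+L^2,\qquad m_3=k+2L^2,\qquad m_4=k+L^3 .
\]

Apply \eqref{eq:lin} with $(m,m')=(m_1,m_2)$. Up to a negligible error $X_k=s+y$, where $s=s_k^{m_1}(\Xi_{m_2})$, and $y=O(g^2L^2)$ is a linear function of the $Z_i$ with $k<i\le m_2$.

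Apply \eqref{eq:lin} again with $(m,m')=(m_3,m_4)$. For $k\le i\le m_2$ it gives $X_i=s_i'+O(g^2L^3)$, where $s_i'=s_i^{m_3}(\Xi_{m_4})$. By Lemma~\ref{le:exp}, $Z_i$ equals the centred version of $\frac12D^2\cQ_i(T_i)(s_i',s_i')$ up to $O(g^3L^3)$ in $L^4$. Making this substitution in $y$ defines a germ $y'$, with $y-y'=O(g^3L^5)$ in $L^4$.

Now expand $Q_k$ to third order. Up to a null term, a constant, and an error $O(g^4L^5)$ in $L^2$, the new noise $\pi_k$ is the value at $\varphi=0$ of
\[
\tfrac12D^2\cQ_k(T_k)(s,s)+D^2\cQ_k(T_k)(s_k',y')+\tfrac16D^3\cQ_k(T_k)(s_k',s_k',s_k').
\]
The error contributes $O(g^5L^5)$ to \eqref{eq:orth}. By Lemma~\ref{le:scale}(b), $\Xi_{k'}$ is $O(g)$ at every scale coarser than $k'$, so Wick's rule applies to the other terms.

The first term is a quadratic filtered polynomial of depth $m_1$ in $\Xi_{m_2}$. Its covariance with $\Xi_{k'}$ is a third cumulant, and is $O(2^{CL-cL^2})$.

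The other two are sums of cubic and linear filtered polynomials of depth $m_3$ in $\Xi_{m_4}$. Up to fourth cumulants of size $O(2^{CL^2-cL^3})$, their contribution is a sum of pairings. In each pairing, one variable $y_i$ in \eqref{eq:filter} is paired with $\Xi_{k'}$ integrated over $\R\times\T^d$. That covariance does not depend on $y_i$, and $b$ has zero integral in $y_i$. So every pairing vanishes, which proves \eqref{eq:orth}.

\subsubsection*{Step 5. The flow over $J$ scales}

Let $n\ge J$, $m=n+J$ and $m'=m+J^2<N$. We claim that, uniformly in $n$,
\begin{equation}\label{eq:euler}
(V_n,\Sigma_n)-(V_m,\Sigma_m)=g^2J\big(\log2\cdot(B_1,B_2)(V_m,\Sigma_m)+o(1)\big).
\end{equation}
By Lemma~\ref{le:exp} and \eqref{eq:freeze}, for $n<k\le m$ we have
\[
\big[\Rem_k-\tfrac12D^2\cQ_k(F_k^0)(F_k^1,F_k^1)\big]_{k,2}\lesssim g^2\epsilon_k,\qquad\sum_{n<k\le m}\epsilon_k\lesssim1 .
\]
On the other hand,
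\[
F_n^2=\sum_{n<k\le m}\Big(D\cQ_k(F_k^0)F_k^2+\tfrac12D^2\cQ_k(F_k^0)(F_k^1,F_k^1)\Big).
\]
By (Q3) and (Q4), the first summand has a mean with no local part, and its value at $\varphi=0$ is null. Put $\Delta=\Xi_n-\Xi_m$. It follows that
\[
V_n-V_m=(\Loc\E F_n^2)^{\rm crit}+O(g^2),\qquad\sigma\big(\Delta-F_n^2(0)\big)\lesssim g^2 .
\]

The germ $F_n^2$ is a filtered polynomial of depth $m$ in $\Xi_{m'}$. By Wick's rule we may replace $\Xi_{m'}$ by $g\xi_{\Sigma_{m'}}$, with an error $O(2^{CJ-cJ^2})$. Its kernels decay exponentially at scale $2^{-n}$ and $n\ge J$, so replacing the torus by $\R^d$ also has a negligible effect. By \eqref{eq:crude}, $\Sigma_{m'}=\Sigma_m+O(gJ^2)$. Lemma~\ref{le:log} and \eqref{eq:frozen} now give the first component of \eqref{eq:euler}, together with
\[
\langle\Delta,\Delta\rangle=g^4\big(J\log2\cdot B_2(V_m,\Sigma_m)+O(\sqrt J)\big).
\]

It remains to bound the cross terms in $\langle\Xi_m+\Delta,\Xi_m+\Delta\rangle$. By \eqref{eq:orth} and \eqref{eq:crude},
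\begin{align*}
|\langle\Delta,\Xi_m\rangle|&\lesssim\sum_{n<k\le m}|\langle\pi_k,\Xi_{m+L^3}\rangle|+\sigma(\Delta)\,\sigma(\Xi_m-\Xi_{m+L^3})\\
&\lesssim g^5L^5J+g^4\sqrt JL^3=o(g^4J),
\end{align*}
because $J=L^7$. This proves \eqref{eq:euler}.

\subsubsection*{Step 6. End of the induction}

For any $n$, the scales between $n$ and $N$ can be covered by blocks as in Step 5, apart from $O(J^2)$ scales. By \eqref{eq:crude}, each of the latter changes $(V,\Sigma)$ by $O(g)$, so their total effect is $o(1)$. The vector field $(B_1,B_2)$ is bounded on the set where $|V|\le\eta$ and $|\Sigma|\le|\Sigma^0|+1$. Hence $|\Sigma_n-\Sigma^0|\le C\theta+o(1)$. For small $\theta$ this is the third bound in \eqref{eq:ind}, and the induction is complete.

Relation \eqref{eq:euler} is a consistent Euler scheme for \eqref{eq:ode}, with step $g^2J\log2\to0$. Since the vector field is bounded and Lipschitz, the flow exists up to time $\theta$, and
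\begin{equation}\label{eq:limit}
(V_n,\Sigma_n)\to(V_\theta,\Sigma_\theta)\qquad\text{as $\eps\downarrow0$, uniformly for }n\le L .
\end{equation}

\subsubsection*{Step 7. The counterterm}

Consider the map
\[
(M_n)_{0\le n\le N}\longmapsto\Big(-\sum_{0<m\le n}\ell_m^{\rm rel}\Big)_{0\le n\le N}.
\]
By \eqref{eq:crude}, its $n$-th component has norm $O(g^2)$ at scale $n$. So it preserves the compact convex set of parameters of Step 0. It is also continuous. Indeed, by downward induction each grade of each $Q_n$ depends continuously on the parameters for every realisation of the noise, and it obeys a deterministic bound, so dominated convergence applies.

We choose a fixed point, which exists by Brouwer's theorem, and we set $M_\eps=M_N$. Then $M_{n-1}=M_n+\ell_n^{\rm rel}$, and \eqref{eq:H} becomes
\begin{equation}\label{eq:rec}
H_N=g\,\xi_\eps+P+M_\eps,\qquad H_{n-1}=H_n+Q_n-e_n .
\end{equation}

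\section{Proof of the main theorem: convergence}\label{sec:conv}

In this section all germs are causal.

\subsubsection*{Step 8. The truncation is not used}

Let $\Omega_\eps$ be the event that $8^R|H_{n,R}|_n(y)\le\eta$ for all $n$, all $R$ and all $y$ with time coordinate at most $3$. At scale $n$ only $O(2^{n\fd})$ boxes are involved. By \eqref{eq:ind} and Markov's inequality with exponent $p$,
\[
\mathbb P(\Omega_\eps^c)\lesssim\sum_{n\le N}\sum_{R\ge1}2^{n\fd}\Big(\frac{C\,2^{-R}Ag\sqrt p}{\eta}\Big)^p\lesssim2^{N\fd-p}\to0,
\]
provided $\theta$ is small, since $g\sqrt p\lesssim\sqrt\theta$. On $\Omega_\eps$ we have $\tilde H_n=H_n$ on $\{t<2\}$ for every $n$.

\subsubsection*{Step 9. Existence of the solution}

Put $\Phi_n=\tilde H_n+Q_n$. This germ has size $O(\eta)$, and $\Phi_n(\varphi)=\tilde H_n(\varphi+G_n*\Phi_n(\varphi))$. Let $\varpi(t)$ be smooth, equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. For small $\eta$ and $h_0$ the equation
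\begin{equation}\label{eq:top}
v=\varpi\,\big(K*h+G_{-1}*\Phi_0(v)\big)
\end{equation}
is a contraction on the causal fields with $\|v\|_0\le1/2$. Let $v_0$ be its solution, and define
\[
f_n=\Phi_n(v_n),\qquad v_{n+1}=v_n+G_n*f_n\qquad(0\le n\le N).
\]
This is legitimate, because $\|v_{n+1}\|_{n+1}\le2^{-\delta}(\|v_n\|_n+C\eta)\le1/2$ for $n<N$.

On $\Omega_\eps$ and for $t<1$, relation \eqref{eq:rec} gives
\[
f_{n-1}=H_{n-1}(v_n)=f_n-e_n,\qquad f_N=H_N(v_{N+1}).
\]
By \eqref{eq:kill}, the kernels do not see the differences $e_n$. So $v_{N+1}=K*(h+f_N)$, which means that $v_{N+1}$ solves \eqref{eq:spde} for $t<1$. By uniqueness it is $u_\eps$. This proves (1), and shows that on $\Omega_\eps$
\begin{equation}\label{eq:rep}
u_\eps=v_0+(G_0+\dots+G_N)*\Phi_0(v_0)\qquad\text{for }t<1 .
\end{equation}

\subsubsection*{Step 10. The limiting equations}

For fixed $m$ put $K_m=G_{-1}+\dots+G_m$, which does not depend on $N>m$, and put $K_\infty=K$. Let $\cH^a$ be the Sobolev space of order $a$ of distributions on $(-\infty,1)\times\T^d$ supported in $\{t\ge0\}$. For $|\alpha|\le\kappa$, the multiplier bounds in the proof of Lemma~\ref{le:log} show that convolution with $\partial^\alpha K_m$ is bounded on $\cH^a$, uniformly in $m$, and converges strongly as $m\to\infty$.

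Take $a=d+2$. Then $\cH^a$ is an algebra which acts by multiplication on $\cH^{-a}$, and $\one_+\xi_{\Sigma_\theta}\in\cH^{-a}$. For $m\le\infty$ consider
\begin{align}
\bar u^m&=K*h+K_m*f,&f&=V_\theta(\bar u^m),\label{eq:um}\\
w^m&=K_m*f',&f'&=DV_\theta(\bar u^m)\,w^m+\one_+\xi_{\Sigma_\theta}.\label{eq:wm}
\end{align}
Since $V_\theta$ and $h$ are small, \eqref{eq:um} is a contraction for $f$ in the unit ball of $\cH^a$, and \eqref{eq:wm} is a contraction for $f'$ in $\cH^{-a}$, uniformly in $m$. For $m=\infty$ this defines $\bar u$ and $w$, and we have $\bar u^m\to\bar u$ and $w^m\to w$. For finite $m$ these are Volterra equations with smooth kernels, so their solutions are unique without any smallness condition.

\subsubsection*{Step 11. Passage to the limit}

By Lemma~\ref{le:exp} and the bound on the truncation in its proof,
\[
\Phi_0=\bar T+\bar X+O(g^2),\qquad\bar T=T_0+\cQ_0(T_0),\qquad\bar X=X_0+\cA_0X_0=O(g).
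\]
These bounds hold in every fixed $L^q$, uniformly over the fields in the unit ball and over the compact region $0\le t\le2$. Let $\bar v$ solve \eqref{eq:top} with $\bar T$ in place of $\Phi_0$, and put
\[
\bar u_\eps=\bar v+(G_0+\dots+G_N)*\bar T(\bar v).
\]
This is deterministic, and it vanishes if $h=0$. Since \eqref{eq:top} is a holomorphic contraction,
\begin{equation}\label{eq:resp}
v_0-\bar v=\big(1-\varpi\,G_{-1}*D\bar T(\bar v)\big)^{-1}\varpi\,G_{-1}*\bar X(\bar v)+O(g^2).
\end{equation}

Fix $m$ and a test function $\psi$ supported in $\{t<1\}$. We apply \eqref{eq:freeze} with $k=0$ and $m'=L$, and we use \eqref{eq:limit} to replace $V_m$ by $V_\theta$. Thus $\bar T$ and $g^{-1}\bar X$ are approximated, up to $O(2^{-cm})+o(1)$, by the terms of order zero and one in $s$ of the solution of
\[
f=s\,g^{-1}\Xi_L+V_\theta\big(\varphi+(G_0+\dots+G_m)*f\big).
\]
By Cauchy's estimate the same holds for derivatives in $\varphi$. Dropping $G_{m+1},\dots,G_N$ from \eqref{eq:rep} changes the resulting test function by $O(2^{-cm})$ in $C^r$. From \eqref{eq:rep} and \eqref{eq:resp} we obtain, in probability,
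\begin{align*}
\bar u_\eps(\psi)&=\bar u^m(\psi)+O(2^{-cm})+o(1),\\
g^{-1}(u_\eps-\bar u_\eps)(\psi)&=g^{-1}\Xi_L(\Psi_m)+O(2^{-cm})+o(1).
\end{align*}
Here $\Psi_m$ is the smooth deterministic test function for which $w^m(\psi)=(\one_+\xi_{\Sigma_\theta})(\Psi_m)$. It is obtained from the adjoint of \eqref{eq:wm} and does not depend on $\eps$.

By Lemma~\ref{le:wick} and \eqref{eq:limit}, every cumulant of $g^{-1}\Xi_L(\Psi_m)$ converges to that of the Gaussian variable $w^m(\psi)$. We let $\eps\downarrow0$ and then $m\to\infty$. By Step 10, $\bar u_\eps(\psi)\to\bar u(\psi)$, and $g^{-1}(u_\eps-\bar u_\eps)(\psi)$ converges in law to $w(\psi)$. Since $\psi$ is arbitrary, this proves (3). Statement (2) follows because $g\to0$. \qed

\section{Applications}\label{sec:app}

In this section $\xi_\eps$ is standard white noise, convolved with a compactly supported mollifier which is even in $x$. Any other noise satisfying Assumptions~\ref{as:xi} and~\ref{as:S} with the same $\Sigma^0$ gives the same limits.

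\subsection*{The KPZ equation in two dimensions}

\begin{corollary}
Let $\Lambda$ be any real symmetric $2\times2$ matrix, and let $\fh_\eps$ solve \eqref{eq:kpz} on $\T^2$ with $\fh_\eps(0)=0$. For small $\theta$, the field $g^{-1}\nabla\fh_\eps$ converges in law for $t<1$ to $\nabla\fh$, where
\[
\partial_t\fh=\operatorname{div}(\nu\nabla\fh)+\sqrt\Sigma\,\xi,\qquad\fh(0)=0 .
\]
The pair $(\nu,\Sigma)$ is the value at time $\theta$ of the solution, started at $(I,1)$, of
\begin{equation}\label{eq:wolf}
\dot\nu=\frac{\Sigma\,\nu^{1/2}\big(2\Theta^2-(\tr\Theta)\Theta\big)\nu^{1/2}}{16\pi\sqrt{\det\nu}},\qquad
\dot\Sigma=\frac{\Sigma^2\big((\tr\Theta)^2+2\tr\Theta^2\big)}{32\pi\sqrt{\det\nu}},
\end{equation}
where $\Theta=\nu^{-1/2}\Lambda\nu^{-1/2}$.
\end{corollary}

\begin{proof}
By Example~\ref{ex:list}, Theorem~\ref{th:main} applies to $u=\nabla\fh_\eps$ with $M_\eps=0$. On gradients, an element of $\cV$ has the form $\operatorname{div}((\nu-I)\nabla\fh)+\langle\nabla\fh,\Lambda\nabla\fh\rangle$. The substitution $x\mapsto\nu^{1/2}x$ replaces $(\nu,\Lambda,\Sigma)$ by $(I,\Theta,\Sigma/\sqrt{\det\nu})$, so it is enough to compute the flow at $\nu=I$.

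The linear solution has covariance $\Sigma e^{-|k|^2|t|}/(2|k|^2)$ at spatial frequency $k$. We integrate first over time and then over $1\le|k|\le e$. The second expression in \eqref{eq:loop} gives
\[
B_2=\int\frac{\Sigma^2\langle k,\Lambda k\rangle^2}{2|k|^6}\frac{\mathrm dk}{(2\pi)^2}=\frac{\Sigma^2\big((\tr\Lambda)^2+2\tr\Lambda^2\big)}{32\pi}.
\]
On the background $\varphi=\nabla e^{i\langle l,x\rangle}$, the linear term of the first expression has integrand
\[
-\frac{2\Sigma\,\langle l,\Lambda k\rangle\,\langle k,\Lambda(k+l)\rangle}{|k|^2\,(|k|^2+|k+l|^2)} .
\]
Its part of degree two in $l$ integrates to $-\frac\Sigma{16\pi}\langle l,(2\Lambda^2-(\tr\Lambda)\Lambda)l\rangle$. This gives $\dot\nu$. Finally, a constant background only translates the temporal frequency in the integrand. It does not change the integral, so $\Lambda$ stays constant.
\end{proof}

The system \eqref{eq:wolf} is Wolf's flow \cite{Wol91}. For $\Lambda=\lambda I$ it gives $\nu=I$ and $\Sigma=(1-\lambda^2\theta/4\pi)^{-1}$. For $\Lambda=\operatorname{diag}(\lambda,-\lambda)$ it gives $\nu=\Sigma I$ and $\Sigma=(1+\lambda^2\theta/4\pi)^{1/2}$. After a change of units these are the constants of \cite{CSZ20} and \cite{CET23}, which were found by two unrelated methods.

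\subsection*{The $\Phi^4$ equation in four dimensions}

\begin{corollary}
Let $\lambda\in\R$ and let $\theta$ be small. There are constants $M_\eps$ with the following property. For small $h$, the solution of
\[
\partial_tu=\Delta u+\lambda u^3+M_\eps u+h+g\,\xi_\eps,\qquad u(0)=0,
\]
on $\T^4$ converges in probability for $t<1$ to the solution of
\[
\partial_t\bar u=\Delta\bar u+\lambda_\theta\bar u^3+h,\qquad\lambda_\theta=\frac{\lambda}{1-9\lambda\theta/(16\pi^2)} .
\]
The fluctuations converge in law to the solution of $\partial_tw=\Delta w+3\lambda_\theta\bar u^2w+\xi$.
\end{corollary}

\begin{proof}
For $V=\lambda u^3$ we have $V_2=0$, so $B_2=0$. The first expression in \eqref{eq:loop} is $3\lambda\varphi\,\E w^2$. Its linear term contains no derivatives of $\varphi$, so it has no critical part. Its cubic term, for constant $\varphi$, is
\[
18\lambda^2\varphi^3\int_{1\le|k|\le e}\frac1{4|k|^4}\frac{\mathrm dk}{(2\pi)^4}=\frac{9\lambda^2}{16\pi^2}\,\varphi^3 .
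\]
Hence $\dot\lambda=9\lambda^2/(16\pi^2)$.
\end{proof}

\subsection*{Yang--Mills in four dimensions}

Let $\mathfrak g$ be the Lie algebra of a compact group. In the DeTurck gauge, the Langevin equation for a connection $A:\R\times\T^4\to\mathfrak g^4$ is
\[
\partial_tA_i=\Delta A_i+\sum_j\big[A_j,\,2\partial_jA_i-\partial_iA_j+[A_j,A_i]\big]+(M_\eps A)_i+g\,\xi_{\eps,i},
\]
see \cite{CCHS24} for dimension three. It belongs to the second family of Example~\ref{ex:list}. So for small $\theta$ there is a linear counterterm $M_\eps$ for which the solution started at $0$ exists up to time $1$ with probability tending to one, and $g^{-1}A$ converges in law to a Gaussian field with coefficients given by \eqref{eq:ode}. We do not compute this flow, and we make no claim about gauge covariance of the limit.

\begin{thebibliography}{BCCH21}

\bibitem[BBS19]{BBS19} R.~Bauerschmidt, D.~C. Brydges and G.~Slade. \emph{Introduction to a renormalisation group method}. Lecture Notes in Math. 2242, Springer, 2019.

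\bibitem[BK91]{BK91} J.~Bricmont and A.~Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} \textbf{142} (1991).

\bibitem[BCCH21]{BCCH21} Y.~Bruned, A.~Chandra, I.~Chevyrev and M.~Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} \textbf{23} (2021).

\bibitem[BHZ19]{BHZ19} Y.~Bruned, M.~Hairer and L.~Zambotti. Algebraic renormalisation of regularity structures. \emph{Invent. Math.} \textbf{215} (2019).

\bibitem[CET23]{CET23} G.~Cannizzaro, D.~Erhard and F.~Toninelli. Weak coupling limit of the anisotropic KPZ equation. \emph{Duke Math. J.} \textbf{172} (2023).

\bibitem[CGT24]{CGT24} G.~Cannizzaro, M.~Gubinelli and F.~Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. \emph{Comm. Math. Phys.} \textbf{405} (2024).

\bibitem[CSZ20]{CSZ20} F.~Caravenna, R.~Sun and N.~Zygouras. The two-dimensional KPZ equation in the entire subcritical regime. \emph{Ann. Probab.} \textbf{48} (2020).

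\bibitem[CSZ23]{CSZ23} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} \textbf{233} (2023).

\bibitem[CZ20]{CZ20} F.~Caravenna and L.~Zambotti. Hairer's reconstruction theorem without regularity structures. \emph{EMS Surv. Math. Sci.} \textbf{7} (2020).

\bibitem[CCHS24]{CCHS24} A.~Chandra, I.~Chevyrev, M.~Hairer and H.~Shen. Stochastic quantisation of Yang--Mills--Higgs in 3D. \emph{Invent. Math.} \textbf{237} (2024).

\bibitem[CH16]{CH16} A.~Chandra and M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

\bibitem[CD20]{CD20} S.~Chatterjee and A.~Dunlap. Constructing a solution of the $(2+1)$-dimensional KPZ equation. \emph{Ann. Probab.} \textbf{48} (2020).

\bibitem[DS26]{DS26} Y.~Deng and H.~Shen. The four-dimensional Anderson model: a case study for critical SPDEs. arXiv:2607.10105.

\bibitem[Duc21]{Duc21} P.~Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

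\bibitem[DG22]{DG22} A.~Dunlap and Y.~Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} \textbf{50} (2022).

\bibitem[FNS77]{FNS77} D.~Forster, D.~R. Nelson and M.~J. Stephen. Large-distance and long-time properties of a randomly stirred fluid. \emph{Phys. Rev. A} \textbf{16} (1977).

\bibitem[GR26]{GR26} S.~Gabriel and T.~Rosati. Fluctuations in the weakly coupled 4D Anderson Hamiltonian. arXiv:2602.22509.

\bibitem[GK85]{GK85} K.~Gaw\c edzki and A.~Kupiainen. Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model. \emph{Comm. Math. Phys.} \textbf{99} (1985).

\bibitem[Gu20]{Gu20} Y.~Gu. Gaussian fluctuations from the 2D KPZ equation. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} \textbf{8} (2020).

\bibitem[Hai14]{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} \textbf{198} (2014).

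\bibitem[Ker21]{Ker21} H.~Kern. A stochastic reconstruction theorem. arXiv:2107.03867.

\bibitem[Kup16]{Kup16} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} \textbf{17} (2016).

\bibitem[Pin94]{Pin94} I.~Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.} \textbf{22} (1994).

\bibitem[Wol91]{Wol91} D.~E. Wolf. Kinetic roughening of vicinal surfaces. \emph{Phys. Rev. Lett.} \textbf{67} (1991).

\end{thebibliography}

\end{document}
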